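\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\II}{\operatorname{II}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^m}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}

\title[Relative isoperimetric comparison in all dimensions]{Isoperimetric comparison for manifolds with nonnegative sectional curvature and uniformly convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

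\begin{document}

\begin{abstract}
Let $M$ be a compact Riemannian $n$-manifold, $n\ge3$, with nonnegative sectional curvature, whose boundary has principal curvatures at least $1$. We show that the normalized relative isoperimetric profile of $M$ is nowhere smaller than that of the Euclidean unit ball, and that the two profiles meet at a volume fraction in $(0,1)$ only when $M$ is the ball. This extends the theorem of Xia and Zheng on surfaces to every dimension. It follows from a sharp lower bound for the area of free boundary hypersurfaces with bounded mean curvature, which we prove by transporting the hypersurface to a weighted hemisphere lying over $M$.
\end{abstract}
\maketitle

\section{Introduction}

Among closed $n$-manifolds with $\Ric\ge n-1$, the round sphere has the smallest normalized isoperimetric profile. This is the L\'evy--Gromov inequality \cite{Gr}, whose proof rests on the Heintze--Karcher comparison \cite{HK}. Bayle--Rosales \cite{BR} and Morgan \cite{Mo} extended it to manifolds with convex boundary, and Milman \cite{Mi} found the sharp form under curvature, dimension and diameter bounds. None of these results takes account of a positive lower bound on the convexity of the boundary.

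Such a bound is a strong condition. If $\Ric\ge0$ and $\II_{\partial M}\ge1$, a complete manifold is compact by Yan--Zhu \cite{YZ}, and Wang \cite{Wa} conjectured that its boundary has area at most $|\mathbb S^{n-1}|$. The natural model is the Euclidean unit ball $\B^n$. Throughout, $|\cdot|$ is the Hausdorff measure of the appropriate dimension.

\begin{defn}
The normalized relative isoperimetric profile of a compact manifold $M$ with boundary is
\[
 h_M(t)=\frac1{|M|}\inf\bigl\{|\partial^*E\cap\inte M|:\ |E|=t|M|\bigr\},\qquad 0\le t\le1,
\]
where $E\subset M$ ranges over sets of finite perimeter and $\partial^*E$ is the reduced boundary.
\end{defn}

Xia and Zheng \cite{XZ2} raised the following problem.

\begin{question}
If $M^n$ is compact and connected, $\Ric_M\ge0$ and $\II_{\partial M}\ge g|_{T\partial M}$, must $h_M\ge h_{\B^n}$?
\end{question}

They gave a positive answer, with rigidity, for nonnegatively curved surfaces in \cite{XZ2} and for $n=3$ in \cite{XZ3}. Both proofs estimate the second variation of an isoperimetric interface, using that it is a curve or a surface. For $n\ge4$ the problem is recorded as open in \cite{XZ3}, and we have found no proof in these dimensions even for convex domains in $\R^n$. We settle it for nonnegative sectional curvature.

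\begin{thm}\label{thm:main}
Let $(M^n,g)$, $n\ge3$, be a compact connected Riemannian manifold with smooth nonempty boundary such that
\begin{equation}\label{eq:hyp}
 \Sec_M\ge0,\qquad \II_{\partial M}\ge g|_{T\partial M}.
\end{equation}
Then $h_M(t)\ge h_{\B^n}(t)$ for all $t\in[0,1]$. Equality holds at some $t\in(0,1)$ if and only if $M$ is isometric to $\B^n$.
\end{thm}

For $n=2$ this statement is the main theorem of \cite{XZ2}, so it now holds in all dimensions. For $n=3$ the result of \cite{XZ3} is stronger. For $n\ge4$ the Question under the sole assumption $\Ric\ge0$ remains open, since our argument uses the sectional curvature in an essential way.

Theorem~\ref{thm:main} is deduced from an area bound that needs neither stability nor constant mean curvature. For $k>0$ let $\Sigma_k\subset\B^n$ be a spherical cap of radius $1/k$ orthogonal to $\partial\B^n$, and let $\Sigma_0$ be an equatorial disk. The mean curvature $H$ is the trace of the second fundamental form.

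\begin{thm}\label{thm:area}
Let $M$ be as in Theorem~\ref{thm:main} and $k\ge0$. Let $\Sigma$ be either the relative boundary of an isoperimetric region, or a nonempty smooth compact embedded hypersurface that meets $\partial M$ orthogonally along $\partial\Sigma=\Sigma\cap\partial M$ (which may be empty). If $|H|\le(n-1)k$ on the regular part of $\Sigma$, then
\begin{equation}\label{eq:area}
 \frac{|\Sigma|}{|M|}\ge\frac{|\Sigma_k|}{|\B^n|}.
\end{equation}
If equality holds, then $M$ is isometric to $\B^n$.
\end{thm}

For $M=\B^n$ and $k=0$, this is the codimension one case of Brendle's area bound \cite{Br}. Since $h_{\B^n}$ is concave, Theorem~\ref{thm:main} also gives the sharp relative Cheeger constant, obtained for $n=3$ in \cite{XZ3}.

\begin{cor}
Under the hypotheses of Theorem~\ref{thm:main}, every set of finite perimeter with $0<|E|\le|M|/2$ satisfies
\[
 |\partial^*E\cap\inte M|\ge\frac{2|\B^{n-1}|}{|\B^n|}\,|E|.
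\]
\end{cor}

\medskip
\noindent\textbf{Proof strategy.}
Let $r$ be one minus the distance to $\partial M$. After smoothing, $r^2/2$ has Hessian at least $g$. The graph of $\sqrt{1-r^2}$ in $M\times\R$ is therefore a ``hemisphere'' with curvature at least $1$, on which weighted L\'evy--Gromov inequalities hold. These are sharp for equators but not for the caps $\Sigma_k$, so we first move $\Sigma$.

We attach a cone to $\partial M$ and follow the normal geodesics of $\Sigma$ until their length equals $f(r)$, for a suitable function $f$. In the model, the right choice of $f$ carries $\Sigma_k$ to a flat disk through the origin. The Heintze--Karcher comparison bounds a weighted area of the resulting front by $|\Sigma|$. A gradient flow then maps the front into the hemisphere without increasing weighted area. Finally, we let $f$ run through a one-parameter family and stop when the image bisects the hemisphere. Interfaces that do not meet $\partial M$ need no separate treatment.

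Several ingredients come from earlier work. The smoothing is due to Xia--Xiong \cite{XX}, who used it for Steklov eigenvalues under \eqref{eq:hyp}, and the gradient flow is a version of Sharafutdinov's retraction \cite{Sh}. Akopyan--Karasev \cite{AK1} bounded the waist of $\B^n$ by viewing it as the Archimedes projection of a sphere. Radial maps matching the areas of equatorial disks appear in \cite{AK2} and in Zhu's work \cite{Zh} on widths of balls. Outward normal geodesics of the interface are used in \cite{XZ3} to rule out closed interfaces.

Section~2 contains background on $M$ and its isoperimetric regions. Section~3 treats the model space and constructs the functions $f$. The area estimate is proved in Section~4, and the two theorems in Section~5.

\section{Preliminaries}

From now on $M$ satisfies the hypotheses of Theorem~\ref{thm:main} and $m=n-1\ge2$. By the Gauss equation, $\Sec_{\partial M}\ge1$. Put
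\[
 \rho=\dist(\cdot,\partial M),\qquad r_0=1-\rho,\qquad V_0=\frac{1+r_0^2}2,
\]
and for $0\le q\le1$ let
\[
 \omega_q=\int_{\B^n}(1-|x|^2)^{\frac{q-1}2}\dd x.
\]

\begin{prop}\label{prop:volume}
We have $r_0\ge0$, and for $0\le q\le1$,
\[
 \int_M(1-r_0^2)^{\frac{q-1}2}\ge\frac{|M|}{|\B^n|}\,\omega_q.
\]
\end{prop}

\begin{proof}
By \cite{HK}, inward normal geodesics of $\partial M$ stop minimizing by time $1$. Until then, the Jacobian of the normal exponential map divided by $(1-\rho)^m$ is nonincreasing. Hence $u^{-n}|\{r_0\le u\}|$ is nondecreasing, and $|\{r_0\le u\}|\le u^n|M|$. The claim follows because $(1-u^2)^{(q-1)/2}$ is nondecreasing in $u$.
\end{proof}

\begin{defn}
A \emph{potential} on $(M,g)$ is a smooth function $V>\frac12$ with $\nabla^2V\ge g$ and $V=1-\rho+\rho^2/2$ near $\partial M$.
\end{defn}

A potential has exactly one critical point, and the other trajectories of $\nabla V$ reach $\partial M$. The function $2V-1-|\nabla V|^2$ is nonincreasing along these trajectories and vanishes on $\partial M$. Therefore
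\begin{equation}\label{eq:gradient}
 |\nabla V|^2\le2V-1.
\end{equation}

\begin{prop}\label{prop:potential}
There are numbers $\lambda_i\uparrow1$ and potentials $V_i$ on $(M,\lambda_i^2g)$ such that $V_i\to V_0$ uniformly and $\dd V_i\to\dd V_0$ almost everywhere. On a collar of $\partial M$ independent of $i$, each $V_i$ is a decreasing function of $\rho$. In particular, $M$ is diffeomorphic to a ball.
\end{prop}

\begin{proof}
Fix $\rho_0>0$ such that $\{\rho\le2\rho_0\}$ avoids the cut locus of $\partial M$. By \cite[Section~3 and the proof of Theorem~1.1]{XX}, for $\lambda<1$ close to $1$ there is a smooth function $U_\lambda$ with $\nabla^2U_\lambda\le-\lambda g$ that equals $\rho-\rho^2/2$ on this collar and converges to $\rho-\rho^2/2$ uniformly on $M$ as $\lambda\to1$.

Choose a smooth $\psi$ with $\psi(u)=u^2/2$ near $0$, $\psi'\ge0$, $\psi''\le1$, and $\psi$ constant on $[\rho_0,\infty)$. Set
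\[
 V=1-\lambda U_\lambda-\lambda(1-\lambda)\psi(\rho).
\]
Near $\partial M$ we have $V=1-\lambda\rho+(\lambda\rho)^2/2$. Where $\rho\ge\rho_0$ we have $\nabla^2V\ge\lambda^2g$. On the collar $V=\varphi(\rho)$ with $\varphi''\ge\lambda^2$ and $\varphi'\le-\lambda(1-\rho)$. Since $\nabla^2\rho\le-(g-\dd\rho^2)/(1-\rho)$, we get $\nabla^2V\ge\lambda^2g$ there too.

On $\{\rho=\rho_0\}$, in the metric $\lambda^2g$,
\[
 2V-1-|\nabla V|^2=(1-\lambda)\bigl(2\rho_0-\rho_0^2-2\lambda\psi(\rho_0)\bigr)>0.
\]
By the monotonicity used for \eqref{eq:gradient}, $V>\frac12$ on $\{\rho\ge\rho_0\}$, and hence everywhere. Finally, if convex functions converge uniformly, their differentials converge wherever the limit is differentiable.
\end{proof}

We isolate the properties of $\Sigma$ that will be used.

\begin{defn}\label{def:interface}
A compact set $\Sigma\subset M$ is a \emph{$k$-interface} if the following hold.
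\begin{enumerate}
\item $\inte M\setminus\Sigma$ is the disjoint union of nonempty open sets $E,E'$, and $\Sigma=\overline E\cap\overline{E'}$.
\item A relatively open subset $\Sigma^\circ\subset\Sigma\cap\inte M$ is a smooth hypersurface with $|H|\le mk$, and $\Hm(\Sigma\setminus\Sigma^\circ)=0$.
\item If $y\in\inte M\setminus\Sigma$, then every point of $\Sigma$ nearest to $y$ lies in $\Sigma^\circ$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:regularity}
The profile $h_M$ is continuous, vanishes at $0$ and $1$, and satisfies $h_M(t)=h_M(1-t)$. For each $t\in(0,1)$ there is an isoperimetric region of volume $t|M|$, and the regular part of its relative boundary has constant mean curvature $H$ with respect to the outward normal. If $\varphi$ is differentiable and $h_M-\varphi$ has a local minimum at $t$, then $H=\varphi'(t)$.

Moreover, every $\Sigma$ as in Theorem~\ref{thm:area} is a $k$-interface.
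\end{prop}

\begin{proof}
For existence, regularity and the properties of $h_M$, see \cite{BR}. A variation supported in the regular part gives a smooth upper support for $h_M$ at $t$ with slope $H$. This implies $H=\varphi'(t)$.

For an isoperimetric region, (1) and (2) are part of the regularity theory. Property (3) is proved in \cite{Gr} for interior points and in \cite{Mo} for boundary points. We recall the reason. At an interior nearest point, a tangent cone of the region is perimeter minimizing and lies on one side of a hyperplane. It is then a half-space, so the point is regular. At a nearest point on $\partial M$, reflection of the tangent cone would give a nontrivial minimizing cone inside a wedge of angle less than $\pi$, which is impossible.

A smooth $\Sigma$ satisfies (1) because $M$ is a ball. A shortest geodesic from an interior point is transversal to the strictly convex boundary. By orthogonality and the first variation formula, it cannot end on $\partial\Sigma$. This gives (3).
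\end{proof}

For $q\in[0,1]$, $D\in(0,\pi]$ and $v\in(0,1)$, give each interval of length $D$ in $[0,\pi]$ the probability density proportional to $\sin^{m+q}$. Let $\mathcal I_{q,D}(v)$ be the least value of this density at a point that cuts off mass $v$, over all such intervals. It is continuous in $(q,v)$.

\begin{prop}[{Weighted L\'evy--Gromov inequality \cite[Corollary~1.4]{Mi}}]\label{prop:LG}
Let $\Omega$ be a geodesically convex smooth domain of diameter at most $D$ in a closed oriented $n$-manifold. Let $q\in(0,1]$, and let $z>0$ be smooth on $\overline\Omega$ with $\Ric-q\nabla^2z/z\ge m+q$. If $F\subset\Omega$ is relatively closed and $\int_Fz^q=v\int_\Omega z^q$, then
\[
 \int_{\partial F\cap\Omega}z^q\dd\Hm\ge\mathcal I_{q,D}(v)\int_\Omega z^q.
\]
\end{prop}

In \cite{Mi} this is stated for the Minkowski content, and Section~2 there shows that the weighted perimeter has the same profile. The left side above dominates the weighted perimeter.

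We only need $v=\frac12$. Put
\[
 \Theta(q,D)=\mathcal I_{q,D}(\tfrac12)\int_0^\pi\sin^{m+q}u\dd u.
\]
Then
\begin{equation}\label{eq:Theta}
 \Theta(q,\pi)=1,\qquad \min_{0\le q\le1}\Theta(q,D)>1\quad\text{if }D<\pi.
\end{equation}
Indeed, by symmetry we may assume that the median $\xi$ of the interval is at most $\pi/2$. The interval then has mass at most
\[
 2\int_0^\xi\sin^{m+q}\le2\sin^{m+q}\xi\int_0^{\pi/2}\sin^{m+q},
\]
by the log-concavity of $\sin$. Equality throughout forces the interval to be $[0,\pi]$.

\section{The model space \texorpdfstring{$\B^n$}{Bn} and the comparison graphs}

Let $E_k$ be the smaller region cut off by $\Sigma_k$. For $k>0$ put
\[
 \alpha=\arctan k,\qquad a=\sqrt{1+k^2},\qquad A_k=\frac{1-\cos\alpha}{k^2}=\frac{a-1}{ak^2}.
\]

\begin{prop}\label{prop:model}
For $t\in(0,\frac12]$ let $k\ge0$ be determined by $|E_k|=t|\B^n|$. Then $h_{\B^n}\in C^1(0,1)$ and
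\[
 h_{\B^n}(t)=\frac{|\Sigma_k|}{|\B^n|},\qquad h_{\B^n}'(t)=mk.
\]
The area $|\Sigma_k|$ is continuous in $k\ge0$, and for $k>0$,
\begin{equation}\label{eq:cap}
 |\Sigma_k|=|\mathbb S^{m-1}|\int_0^{A_k}(2A-k^2A^2)^{\frac{m-2}2}\dd A.
\end{equation}
\end{prop}

\begin{proof}
The regions $E_k$ are isoperimetric by Burago--Maz'ya, see \cite[Theorem~9.26]{Ri}, and the derivative is given by the first variation formula. The cap has angular radius $\alpha$ in its sphere, so $|\Sigma_k|=|\mathbb S^{m-1}|k^{-m}\int_0^\alpha\sin^{m-1}\phi\dd\phi$. Substitute $A=(1-\cos\phi)/k^2$.
\end{proof}

Fix $k>0$ for the rest of this section. Let
\[
 L=\frac ak,\qquad f_*=\tan\frac\alpha2=L-\frac1k.
\]
Then $1+kf_*=a$ and $k(1-f_*^2)=2f_*$. The center of the sphere containing $\Sigma_k$ is at distance $L$ from the origin. Hence the points $x$ at distance $\sqrt{|x|^2+L^2}-1/k$ outside this sphere form a hyperplane through the origin. This suggests the following family, which passes through that distance function.

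\begin{defn}\label{def:graphs}
A \emph{comparison graph} is a pair $(f,b)$, consisting of a function $f(r)$, $r\ge0$, and a number $b\ge1$, of one of the following types.
\begin{enumerate}
\item[(I)] $f$ is constant, with value increasing from $0$ to $f_*$, and $b=\sqrt{1+f^2}$.
\item[(II)] $f=f_*+\sqrt{r^2+\Lambda^2}-\Lambda$, with $\Lambda$ decreasing from $\infty$ to $L$, and $b$ is the positive root of $b^2=1+f(b)^2$.
\item[(III)] $f=\sqrt{r^2+\Lambda^2}-1/k$, with $\Lambda$ increasing from $L$ to $\infty$, and $b=k\Lambda$.
\end{enumerate}
\end{defn}

In type (II) we have $f<\sqrt{r^2+\Lambda^2}$, so $r^2-f^2$ is strictly increasing. It is also unbounded, so $b$ is well defined. At $\Lambda=L$ both (II) and (III) give $b=a$. Thus the three types, taken in order, form one continuous family, and $0\le f'<1$ throughout.

For a comparison graph define functions of $r\in[0,b]$ by
\[
 w=\frac r{1+kf},\qquad \ell'=\frac{\sqrt{1-f'^2}}{1+kf},\qquad A(r)=\int_0^rw\,\ell'.
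\]

\begin{prop}\label{prop:graphs}
Every comparison graph has the following properties.
\begin{enumerate}
\item[(a)] $r^2<1+f(r)^2$ for $0\le r<b$.
\item[(b)] $w^2=2A-\kappa^2A^2$ for a constant $\kappa\in[0,k]$ depending continuously on the graph. Also $A(b)\ge A_k$ and $\kappa^2A(b)\le1-\cos\alpha$.
\item[(c)] $w(b)(1+kf(0))\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
In type (I), (a) and (c) are immediate, and $A=w^2/2$, so $\kappa=0$. The value $A(b)=(1+f^2)/\bigl(2(1+kf)^2\bigr)$ decreases for $f\in[0,f_*]$ and equals $A_k$ at $f=f_*$.

In types (II) and (III) write
\[
 r=\Lambda\sinh u,\qquad C=\cosh u,\qquad \beta=1-\frac{1+kf(0)}{k\Lambda}.
\]
Thus $\beta=1-L/\Lambda$ in (II) and $\beta=0$ in (III). We have $1+kf=k\Lambda(C-\beta)$, and so
\[
 w=\frac{\sinh u}{k(C-\beta)},\qquad \ell'\dd r=\frac{\dd u}{k(C-\beta)}.
\]
Integrating,
\[
 A=\frac{C-1}{k^2(1-\beta)(C-\beta)}=\frac{\Lambda(f-f(0))}{(1+kf(0))(1+kf)}.
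\]
The first expression gives $w^2=2A-\kappa^2A^2$ with $\kappa^2=k^2(1-\beta^2)$.

In type (II), (a) holds because $r^2-f^2$ is increasing. At $r=b$,
\[
 2\Lambda(f-f_*)=b^2-(f-f_*)^2=1-f_*^2+2f_*f=(1-f_*^2)(1+kf).
\]
Hence $A(b)=(1-f_*^2)/(2a)=A_k$. By Cauchy--Schwarz, $w(b)=\sqrt{1+f(b)^2}/(1+kf(b))\ge1/a$, which is (c).

In type (III), $C=a$ at $r=b$. So $A(b)=A_k$ and $w(b)=1/a$, while $1+kf(0)=k\Lambda\ge a$. Finally,
\[
 1+f^2-r^2=L^2+\Lambda^2-\frac2k\sqrt{r^2+\Lambda^2}
\]
is strictly decreasing in $r$ and equals $(\Lambda-L)^2$ at $r=b$. This proves (a).
\end{proof}

Differentiating the identity in (b) gives
\begin{equation}\label{eq:w}
 \frac{w'}{\ell'}=1-\kappa^2A=\sqrt{1-\kappa^2w^2}\ge\cos\alpha.
\end{equation}
In other words, the metric $\ell'^2\dd r^2+w^2g_{\mathbb S^{m-1}}$ is a ball of constant curvature $\kappa^2$. We now match its volume with that of a weighted hemisphere. Let
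\[
 G_q(y)=\int_0^yu^{m-1}(1-u^2)^{\frac{q-1}2}\dd u.
\]

\begin{prop}\label{prop:sigma}
For each comparison graph put $c=w(b)^m$. There are $q\in(0,1]$ and an increasing homeomorphism $\sigma:[0,b]\to[0,\pi/2]$, smooth on $(0,b)$, both depending continuously on the graph, such that
\begin{align}
 c\,\cos^q\sigma\,\sin^{m-1}\sigma\;\sigma'&=w^{m-1}\ell',\label{eq:s1}\\
 c\,\cos^q\sigma\,\sin^m\sigma&\le w^m,\label{eq:s2}\\
 \sin\sigma&\le r,\label{eq:s3}\\
 c\,|\mathbb S^{m-1}|\,G_q(1)&\ge|\Sigma_k|.\label{eq:s4}
\end{align}
For $f\equiv0$ we have $q=c=1$ and $\sin\sigma=r$.
\end{prop}

\begin{proof}
Let $\mu(r)=\int_0^rw^{m-1}\ell'$ and $\theta=\kappa w(b)\le\sin\alpha$. By \eqref{eq:w},
\[
 \mu(r)=c\int_0^{w(r)/w(b)}\frac{u^{m-1}}{\sqrt{1-\theta^2u^2}}\dd u.
\]
Thus $G_1(1)\le\mu(b)/c<G_0(1)$. Since $G_q(1)$ is strictly decreasing in $q$, there is a unique $q\in(0,1]$ with $cG_q(1)=\mu(b)$. Define $\sigma$ by
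\[
 c\,G_q(\sin\sigma(r))=\mu(r).
\]
Differentiation gives \eqref{eq:s1}.

A change of variables gives $G_0(\kappa w)=\theta^mG_q(\sin\sigma)\le G_0(\sin\sigma)$, so $\sin\sigma\ge\kappa w$. Using $\mu$ as the variable, we obtain
\[
 \frac{\dd}{\dd\mu}\bigl(c\cos^q\sigma\sin^m\sigma\bigr)
 =m\cos\sigma-q\frac{\sin^2\sigma}{\cos\sigma}
 \le m\sqrt{1-\kappa^2w^2}=\frac{\dd}{\dd\mu}w^m.
\]
This proves \eqref{eq:s2}.

Inequality \eqref{eq:s3} is trivial for $r>1$. For $r\le1$, the monotonicity of $f$ and Proposition~\ref{prop:graphs}(c) give
\[
 \mu(r)\le\frac{r^m}{m(1+kf(0))^m}\le\frac{c\,r^m}m\le c\,G_q(r),
\]
and \eqref{eq:s3} follows.

Finally, $\mu(b)=\int_0^{A(b)}(2A-\kappa^2A^2)^{(m-2)/2}\dd A$. Since $m\ge2$, $\kappa\le k$ and $A(b)\ge A_k$, comparison with \eqref{eq:cap} yields \eqref{eq:s4}.
\end{proof}

\section{Area estimates}

In this section $k>0$, $V$ is a potential on $(M,g)$, and $\Sigma$ is a $k$-interface with sides $E$ and $E'$.

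Attach to $M$ the cone $\partial M\times[1,\infty)$ with metric $\dd r^2+r^2g_{\partial M}$, and call the result $(X,g)$. In normal coordinates along $\partial M$, the metric is Lipschitz and is smooth up to $\partial M$ from each side. The cone has $\Ric\ge0$ because $\Sec_{\partial M}\ge1$.

Extend $V$ to the cone by $V=(1+r^2)/2$, and set $r=\sqrt{2V-1}>0$ on $M$. Then $V$, $r$ and the vector field $\nabla V$ are smooth on $X$. Also $\nabla^2V\ge g$ off $\partial M$, and $|\nabla r|\le1$ by \eqref{eq:gradient}.

For $x\in\Sigma^\circ$, let $\gamma_x$ be the unit speed geodesic normal to $\Sigma$ that points into $E'$. Since $V\circ\gamma_x$ is uniformly convex, it reaches $\partial M$ transversally. We continue it as the geodesic of the cone with the same velocity, which never returns to $M$. The map $(x,s)\mapsto\gamma_x(s)$ is $C^1$, is smooth on each side of the crossing time, and satisfies the Gauss lemma. Let $J(x,s)$ be its Jacobian, and let $d=\dist_X(\cdot,\overline E)$.

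\begin{prop}\label{prop:HK}
Suppose that $d(y)>0$ and $r(y)^2<1+d(y)^2$. Then $y=\gamma_x(d(y))$ for some $x\in\Sigma^\circ$, and
\[
 0\le J(x,d(y))\le(1+kd(y))^m.
\]
\end{prop}

\begin{proof}
Let $\gamma$ be a shortest unit speed curve from $\overline E$ to $y$. The radial projection of the cone onto $\partial M$ shortens any arc that leaves $M$ and returns. Hence $\gamma$ is a geodesic of $M$ followed by a geodesic of the cone, and either part may be trivial.

If the first part is trivial, then $V(\gamma(0))=1$, $(V\circ\gamma)'(0)\ge0$ and $(V\circ\gamma)''=1$. This gives $r(y)^2\ge1+d(y)^2$, contrary to the assumption. So the first part is nontrivial, and by strict convexity its interior lies in $\inte M$. By Definition~\ref{def:interface}(3), it starts at a point $x\in\Sigma^\circ$. The first variation formula, applied at $x$ and at the crossing point, shows that $\gamma=\gamma_x$.

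As long as $J>0$, the rule $u(\gamma_{x'}(s))=s$ defines near $\gamma$ a $C^1$, piecewise smooth function. It satisfies $u\ge d$, $|\nabla u|=1$ and $\Delta u=\partial_s\log J$. Off $\partial M$, the Riccati equation and $\Ric\ge0$ show that $J^{1/m}$ is concave in $s$.

At the crossing point write $\nabla u=T+u_\eta\eta$, where $\eta$ is the outward normal of $M$, $T$ is tangent to $\partial M$, and $u_\eta>0$. On $T\partial M$, the Hessian of $u$ equals $\nabla^2_{\partial M}u+u_\eta\II$ from inside and $\nabla^2_{\partial M}u+u_\eta g$ from outside. On both sides $\nabla^2u(\nabla u,\cdot)=0$, so $u_\eta^2\nabla^2u(\eta,\eta)=\nabla^2u(T,T)$. The jump of $\Delta u$ from inside to outside is therefore
\[
 -u_\eta\operatorname{tr}(\II-g)-u_\eta^{-1}(\II-g)(T,T)\le0.
\]
So $J^{1/m}$ stays concave across $\partial M$. As $J(x,0)=1$ and $\partial_sJ(x,0)=H\le mk$, we get $J\le(1+ks)^m$ up to the first zero $s_0$ of $J$.

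It remains to show that $s_0\ge d(y)$. Suppose not, and let $y_1=\gamma(s_1)$ with $s_1>s_0$ close to $s_0$. If $\gamma(s_0)\notin\partial M$, let $v=\dist(\cdot,y_1)$. If $\gamma(s_0)\in\partial M$, let $v$ solve $|\nabla v|=1$ in $M$ near $\gamma(s_0)$, with boundary values the cone distance to $y_1$ and with $\nabla v=-\gamma'$ at $\gamma(s_0)$. This Cauchy problem is noncharacteristic by transversality.

In both cases $v$ is smooth up to $\gamma(s_0)$, and $v\ge\dist(\cdot,y_1)$ with equality along $\gamma$. Hence $u+v\ge s_1$, with equality at $\gamma(s)$ for $s<s_0$ close to $s_0$. Thus $\partial_s\log J=\Delta u\ge-\Delta v$ is bounded below as $s\uparrow s_0$. This contradicts $J(x,s_0)=0$.
\end{proof}

On $X\times\R$, with coordinate $z$ on $\R$, put
\[
 W=V+\frac{z^2}2,\qquad R=\sqrt{2W-1}=\sqrt{r^2+z^2}.
\]
Then $\nabla^2W\ge g+\dd z^2$ and $|\nabla W|\le R$. The level set $S=\{W=1\}$ is a smooth sphere in $M\times\R$, and we denote its metric by $\bar g$. Let $S_+=S\cap\{z>0\}$, and let $\nu_q$ be the measure $z^q\dd\mathrm{vol}_{\bar g}$ on $S_+$. Since $S_+$ is the graph of $\sqrt{1-r^2}$ over $\inte M$,
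\begin{equation}\label{eq:nu}
 \nu_q(S_+)=\int_M(1-r^2)^{\frac{q-1}2}\bigl(1-r^2+|\nabla V|^2\bigr)^{\frac12}.
\end{equation}

\begin{prop}\label{prop:hemisphere}
The hemisphere $S_+$ is geodesically convex in $S$, has diameter at most $\pi$, and satisfies $\nabla_S^2z\le-z\bar g$. Let $q\in(0,1]$ and $\diam S_+\le D\le\pi$. If $F\subset S_+$ is relatively closed and $\nu_q(F)=\frac12\nu_q(S_+)$, then
\[
 \int_{\partial F\cap S_+}z^q\dd\Hm\ge\Theta(q,D)\,|\mathbb S^{m-1}|\,G_q(1)\,\frac{\nu_q(S_+)}{\omega_q}.
\]
\end{prop}

\begin{proof}
The second fundamental form of $S$ is $\nabla^2W/|\nabla W|\ge\bar g$. By the Gauss equation $\Sec_S\ge1$, so $\diam S\le\pi$. On $S_+$,
\[
 \nabla_S^2z=-\frac{z\,\nabla^2W}{|\nabla W|^2}\le-z\bar g.
\]
Hence $\Ric_S-q\nabla_S^2z/z\ge m+q$.

The map $z\mapsto-z$ is an isometry of $S$, so shortest geodesics between points of $S_+$ stay in $S_+$. As $z$ is concave along them, the domains $\{z>\delta\}$ are geodesically convex. Apply Proposition~\ref{prop:LG} to these domains and let $\delta\to0$. The constant takes the stated form by the beta function identity
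\[
 \frac{\omega_q}{\int_0^\pi\sin^{m+q}}
 =\frac{\pi^{m/2}\,\Gamma(\frac{q+1}2)}{\Gamma(\frac{n+q}2)}
 =|\mathbb S^{m-1}|\,G_q(1).\qedhere
\]
\end{proof}

Given a comparison graph $(f,b)$, let $\sigma$ be as in Proposition~\ref{prop:sigma}. For $y\in X$ with $r(y)<b$, the point $(y,r\cot\sigma(r))\in X\times\R$ has $R=r/\sin\sigma\ge1$ by \eqref{eq:s3}. Let $\Psi(y)$ be the point at which its trajectory under $-\nabla W$ meets $S$.

\begin{prop}\label{prop:Psi}
The map $\Psi:\{r<b\}\to S_+$ is a smooth homeomorphism, and $\Psi^{-1}(p)$ depends continuously on $p$ and on the graph. Moreover,
\begin{equation}\label{eq:Psi}
 z\circ\Psi\le\cos\sigma,\qquad
 \Psi^*\bar g\le\frac{\sin^2\sigma}{r^2}(g-\dd r^2)+\sigma'^2\dd r^2.
\end{equation}
\end{prop}

\begin{proof}
Follow the flow of $+\nabla W$ from $p\in S_+$, with time $\tau\ge0$. Then $(\log z)'=1$ and $0\le(\log r)'\le1$. So $r$ and $z/r$ are nondecreasing, and their product is strictly increasing. Set $\sigma=\pi/2$ for $r\ge b$. The function $z/r-\cot\sigma(r)$ is then nondecreasing in $\tau$, and strictly increasing while $r<b$. It is nonpositive at $\tau=0$ by \eqref{eq:s3}, and it is positive if $r\ge b$ or if $\tau$ is large. Its unique zero determines $\Psi^{-1}(p)$ and depends continuously on the data.

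Let $\Phi_\tau$ be the flow of $-\nabla W$, and let $\Pi:\{R\ge1\}\to S$ be the projection along its trajectories. Since $\nabla^2W\ge g+\dd z^2$, we have $|\dd\Phi_\tau|\le e^{-\tau}$. Since $|\nabla W|\le R$, the time $\tau$ needed to reach $S$ is at least $\log R$. In particular $z\circ\Pi=e^{-\tau}z\le z/R$, which gives the first inequality in \eqref{eq:Psi}.

Let $\xi$ be a tangent vector, and let $\xi^\perp$ be its component orthogonal to $\nabla W$. Then $\dd\Pi(\xi)=\dd\Pi(\xi^\perp)$ is the orthogonal projection of $\dd\Phi_\tau(\xi^\perp)$ to $TS$. Using $|\nabla R|\le1$, we get
\[
 |\dd\Pi(\xi)|^2\le\frac{|\xi^\perp|^2}{R^2}\le\frac{|\xi|^2-\dd R(\xi)^2}{R^2}.
\]
On the hypersurface $z=r\cot\sigma(r)$ we have $(r,z)=R(\sin\sigma,\cos\sigma)$, so $\dd r^2+\dd z^2-\dd R^2=R^2\dd\sigma^2$. This yields the second inequality.
\end{proof}

To each comparison graph we associate the relatively closed set
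\[
 F=\Psi\bigl(\{y:\ r(y)<b,\ d(y)\le f(r(y))\}\bigr)\subset S_+.
\]

\begin{prop}\label{prop:front}
With $c$ and $q$ as in Proposition~\ref{prop:sigma},
\[
 c\int_{\partial F\cap S_+}z^q\dd\Hm\le|\Sigma|.
\]
Moreover, $\nu_q(F)/\nu_q(S_+)$ is continuous along the family of comparison graphs.
\end{prop}

\begin{proof}
Let $\Gamma=\{r<b,\ d=f(r)\}$ if $f>0$, and $\Gamma=\Sigma\cap\inte M$ if $f\equiv0$. Then $\partial F\cap S_+\subset\Psi(\Gamma)$.

Since $f'<1$ and $|\nabla r|\le1$, the function $s\mapsto s-f(r(\gamma_x(s)))$ has positive derivative. So it has at most one zero $s(x)$, and $s(x)$ is a $C^1$ function on the open subset of $\Sigma^\circ$ where it exists. Put $Y(x)=\gamma_x(s(x))$.

By Propositions~\ref{prop:graphs}(a) and~\ref{prop:HK}, $\Gamma$ is covered by the image under $Y$ of the Borel set
\[
 \Sigma'=\{x:\ r(Y(x))<b,\ \ 0\le J(x,s(x))\le(1+ks(x))^m\}.
\]
When $f\equiv0$, this holds up to the $\Hm$-null set $\Sigma\setminus\Sigma^\circ$.

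By the Gauss lemma, $Y^*g-\dd s^2$ has volume element $J(x,s(x))$ relative to that of $\Sigma$. Also $\dd s=f'\dd r$, where we write $r$ for $r\circ Y$. Let $P=Y^*g-\dd r^2\ge0$. Then
\[
 g_1:=\frac{Y^*g-\dd s^2}{(1+ks)^2}=\frac{w^2}{r^2}P+\ell'^2\dd r^2
\]
has volume element at most $1$ on $\Sigma'$. By \eqref{eq:Psi},
\[
 (\Psi\circ Y)^*\bar g\le g_2:=\frac{\sin^2\sigma}{r^2}P+\sigma'^2\dd r^2.
\]
In an orthonormal frame of $T_x\Sigma$, for any $\xi,\zeta\ge0$,
\[
 \det(\xi P+\zeta\dd r^2)=\xi^m\det P+\xi^{m-1}\zeta\,\operatorname{adj}(P)(\dd r,\dd r).
\]
Here $\det P$ and $\operatorname{adj}(P)(\dd r,\dd r)$ are nonnegative. Applying \eqref{eq:s2} to the first term and \eqref{eq:s1} to the second, we obtain
\[
 c\cos^q\sigma\sqrt{\det g_2}\le\sqrt{\det g_1}\le1\qquad\text{on }\Sigma'.
\]
Since $z\circ\Psi\le\cos\sigma$, the area formula for $\Psi\circ Y$ proves the inequality.

The same covering shows that $\Psi(\Gamma)$ has zero $n$-dimensional measure. For $p\notin\Psi(\Gamma)$, the continuity of $\Psi^{-1}(p)$ shows that the condition $p\in F$ is unaffected by small changes of the graph. Dominated convergence gives the last assertion.
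\end{proof}

\begin{prop}\label{prop:key}
There is $q\in(0,1]$ such that, whenever $\diam S_+\le D\le\pi$,
\[
 |\Sigma|\ge\Theta(q,D)\,\frac{\nu_q(S_+)}{\omega_q}\,|\Sigma_k|.
\]
\end{prop}

\begin{proof}
For $f\equiv0$ we have $q=1$, and $F$ is the part of $S_+$ lying over $\overline E$. Definition~\ref{def:interface} is symmetric in $E$ and $E'$, so we may assume that $\nu_1(F)\le\frac12\nu_1(S_+)$.

In type (III), for $r\le b=k\Lambda$,
\[
 f(r)-r\ge(a-k)\Lambda-\frac1k.
\]
On the other hand, $d\le r+\diam M$ on $X$. Hence $F=S_+$ when $\Lambda$ is large.

By continuity, some comparison graph satisfies $\nu_q(F)=\frac12\nu_q(S_+)$. For this graph, Propositions~\ref{prop:front} and~\ref{prop:hemisphere} give
\[
 |\Sigma|\ge c\,|\mathbb S^{m-1}|\,G_q(1)\,\Theta(q,D)\,\frac{\nu_q(S_+)}{\omega_q}.
\]
Now use \eqref{eq:s4}.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
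Take $\lambda_i$ and $V_i$ from Proposition~\ref{prop:potential}. The metric $\lambda_i^2g$ satisfies \eqref{eq:hyp}. In this metric, by Proposition~\ref{prop:regularity}, $\Sigma$ is a $k_i$-interface for $k_i=k/\lambda_i+1/i>0$. Let $S_+^i$ and $q_i$ be the corresponding hemispheres and the exponents from Proposition~\ref{prop:key}. After passing to a subsequence, we may assume that $q_i\to q\in[0,1]$ and that $\diam S^i_+$ converges.

Almost everywhere $|\nabla V_0|=r_0$, so the second factor in the integrand of \eqref{eq:nu} tends to $1$ almost everywhere. By Fatou's lemma and Proposition~\ref{prop:volume},
\[
 \liminf_{i\to\infty}\frac{\nu_{q_i}(S_+^i)}{\omega_{q_i}}
 \ge\frac1{\omega_q}\int_M(1-r_0^2)^{\frac{q-1}2}\ge\frac{|M|}{|\B^n|}.
\]
Proposition~\ref{prop:key} with $D=\pi$ now gives \eqref{eq:area} in the limit.

Suppose that equality holds. By Proposition~\ref{prop:key} and \eqref{eq:Theta}, $\diam S_+^i\to\pi$. Choose $p_i,p_i'\in S_+^i$ at distance $l_i<\pi$ with $l_i\to\pi$. Along a shortest geodesic between them, $z''+z\le0$ and $0<z\le1$. Comparison at the midpoint gives
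\[
 z(p_i)+z(p_i')\le2\cos(l_i/2)\longrightarrow0.
\]
Since $z^2=2(1-V_i)$ on $S_+^i$ and $V_i\to V_0$ uniformly, the projections of $p_i$ and $p_i'$ to $M$ approach $\partial M$.

In the fixed collar, $z$ is monotone along the lift of a normal segment. So the lift joining $p_i$ to the equator $\{z=0\}$ has length at most $\rho+z$ evaluated at $p_i$, which tends to $0$. The same holds for $p_i'$. The equator is isometric to $(\partial M,\lambda_i^2g)$, and we conclude that the intrinsic diameter of $(\partial M,g)$ is at least $\pi$.

The boundary is connected and $\Sec_{\partial M}\ge1$. By Toponogov's maximal diameter theorem it is isometric to $\mathbb S^{n-1}$, so its first nonzero Laplace eigenvalue is $n-1$. A theorem of C.~Y.~Xia \cite{Xi} states that, for a compact $n$-manifold with $\Ric\ge0$ and $\II_{\partial M}\ge1$, this eigenvalue is at least $n-1$, with equality only for $\B^n$. Hence $M$ is isometric to $\B^n$.
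\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $h_M-h_{\B^n}$ is continuous and vanishes at $0$ and $1$. Suppose that it is nonpositive somewhere in $(0,1)$. Then it attains its minimum at some $t_0\in(0,1)$, and by symmetry we may take $t_0\le\frac12$. Choose $k\ge0$ with $|E_k|=t_0|\B^n|$, and let $\Sigma$ be the relative boundary of an isoperimetric region of volume $t_0|M|$.

By Propositions~\ref{prop:regularity} and~\ref{prop:model}, the mean curvature of $\Sigma$ is $h_{\B^n}'(t_0)=(n-1)k$. Theorem~\ref{thm:area} gives
\[
 h_M(t_0)=\frac{|\Sigma|}{|M|}\ge\frac{|\Sigma_k|}{|\B^n|}=h_{\B^n}(t_0)\ge h_M(t_0).
\]
So equality holds in \eqref{eq:area}, and $M$ is isometric to $\B^n$.

Therefore either $h_M>h_{\B^n}$ on all of $(0,1)$, or $M$ is isometric to $\B^n$ and the profiles coincide.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK1} A.~Akopyan and R.~Karasev, \emph{A tight estimate for the waist of the ball}, arXiv:1608.06279.

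\bibitem{AK2} A.~Akopyan and R.~Karasev, \emph{Waist of balls in hyperbolic and spherical spaces}, arXiv:1702.07513.

\bibitem{BR} V.~Bayle and C.~Rosales, \emph{Some isoperimetric comparison theorems for convex bodies in Riemannian manifolds}, Indiana Univ. Math. J. \textbf{54} (2005), 1371--1394.

\bibitem{Br} S.~Brendle, \emph{A sharp bound for the area of minimal surfaces in the unit ball}, Geom. Funct. Anal. \textbf{22} (2012), 621--626.

\bibitem{Gr} M.~Gromov, \emph{Paul L\'evy's isoperimetric inequality}, Appendix~C in Metric Structures for Riemannian and Non-Riemannian Spaces, Birkh\"auser, 1999.

\bibitem{HK} E.~Heintze and H.~Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 451--470.

\bibitem{Mi} E.~Milman, \emph{Sharp isoperimetric inequalities and model spaces for the curvature-dimension-diameter condition}, J. Eur. Math. Soc. \textbf{17} (2015), 1041--1078; arXiv:1108.4609.

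\bibitem{Mo} F.~Morgan, \emph{The Levy--Gromov isoperimetric inequality in convex manifolds with boundary}, J. Geom. Anal. \textbf{18} (2008); arXiv:0710.1975.

\bibitem{Ri} M.~Ritor\'e, \emph{Isoperimetric Inequalities in Riemannian Manifolds}, Birkh\"auser, 2023.

\bibitem{Sh} V.~A.~Sharafutdinov, \emph{The Pogorelov--Klingenberg theorem for manifolds homeomorphic to $\R^n$}, Sibirsk. Mat. Zh. \textbf{18} (1977), 915--925.

\bibitem{Wa} X.~Wang, \emph{On compact Riemannian manifolds with convex boundary and Ricci curvature bounded from below}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{XX} C.~Xia and C.~Xiong, \emph{Escobar's conjecture on a sharp lower bound for the first nonzero Steklov eigenvalue}, Peking Math. J. \textbf{7} (2024); arXiv:1907.07340.

\bibitem{XZ2} C.~Xia and J.~Zheng, \emph{Isoperimetric comparison for surfaces with nonnegative curvature and uniformly convex boundary}, arXiv:2611.11728.

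\bibitem{XZ3} C.~Xia and J.~Zheng, \emph{Isoperimetric comparison for $3$-manifolds with nonnegative Ricci curvature and uniformly convex boundary}, arXiv:2612.15076.

\bibitem{Xi} C.~Y.~Xia, \emph{Rigidity of compact manifolds with boundary and nonnegative Ricci curvature}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1801--1806.

\bibitem{YZ} Z.~Yan and X.~Zhu, \emph{Nonnegative Ricci curvature and uniformly convex boundary forces compactness}, arXiv:2605.31477.

\bibitem{Zh} J.~J.~Zhu, \emph{Widths of balls and free boundary minimal submanifolds}, arXiv:2203.10031.

\end{thebibliography}

\end{document}
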